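# The Conjugacy Problem and the Farrell–Jones Conjecture for Affine Artin Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the conjugacy problem in every Artin group of affine type, and we prove that these groups satisfy the Farrell–Jones conjecture. Both proofs are uniform in the type. They rest on a twisting structure with one twist for each tail of the corresponding $T_{\mathbf n,\mathbf w}$ quiver. We also show that every affine Artin group has a free normal subgroup whose quotient embeds in a Garside group of finite type.

## 1. Introduction

The Artin group of a finite Coxeter group is a Garside group with finitely many simple elements. This finiteness reduces its conjugacy problem to a finite search. It also gives a geometric action on a Helly graph, and with it the Farrell–Jones conjecture [HO2].

The next groups to consider are those of affine type. McCammond and Sulway embedded each of them in a Garside group, which solves the word problem [MS], and Paolini and Salvetti used this embedding to prove the $K(\pi,1)$ conjecture for them [PS]. However, this Garside group has infinitely many simple elements, so neither of the two arguments above applies.

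Greenberg and Kaufman met the same passage from finite to infinite type in cluster algebras [GK]. They describe an affine type by a quiver $T_{\mathbf n,\mathbf w}$ with tails of lengths $n_1,\dots,n_k$. Each tail carries a twist, and the source-sink mutation is a product of these twists and a power of one more twist $\gamma$. The cluster complex becomes finite modulo any nonzero power of $\gamma$. We carry this picture over to Artin groups and obtain the following theorems.

**Theorem 1.1.** *Every Artin group of affine type has solvable conjugacy problem.*

**Theorem 1.2.** *Every Artin group of affine type satisfies the K- and L-theoretic Farrell–Jones conjecture, with coefficients in additive categories and finite wreath products.*

In particular the Whitehead group of an affine Artin group vanishes, as does the reduced projective class group of its integral group ring. Theorem 1.2 follows from a structure theorem.

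**Theorem 1.3.** *Let $A$ be an Artin group of affine type. There is a sequence of homomorphisms from $A$ to Garside groups of finite type, each with free kernel, such that any given finite subset of $A$ is mapped injectively by all but finitely many of them.*

Informally, conjugation by the Coxeter element plays the role of the source-sink mutation. Dividing the simple elements by a large power of it leaves a finite lattice, and this gives Theorem 1.3. For Theorem 1.1 we combine the rotation numbers of the tails into a single *twisting number*, and we show that it controls the infinite families of simple elements.

The types $\widetilde A_n$ and $\widetilde C_n$ are closely related to mapping class groups of punctured spheres [CP], and $\widetilde G_2$ is two-dimensional [HO1], so other methods are available for them. Roushon has studied the Farrell–Jones conjecture for classical series [Ro]. We know of no earlier solution of either problem for $\widetilde E_6,\widetilde E_7,\widetilde E_8$ or $\widetilde F_4$. The $K(\pi,1)$ conjecture has recently been proved for all Artin groups [O1], while the CAT(0) conjecture has been refuted [O2]. We use neither result.

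Several of our tools have models elsewhere. Theorem 4.5 is an analogue of the bounded geodesic image theorem of Masur and Minsky [MM]. We use it as one does for mapping class groups, through Behrstock's inequality [Be] and bounds on conjugators [MM, Ta]. The rotation numbers are versions of Malyutin's twist number [Ma]. The Morse theory in Section 3.2 follows Bestvina [Bv], and the use of Dehn fillings to prove the Farrell–Jones conjecture appears in [ACG].

### 1.1. Structure of the paper

Section 2 reviews Garside germs, the completion of an affine Artin group, and the module category in which the tails appear as tubes. Section 3 constructs the finite quotients and proves Theorems 1.2 and 1.3. Section 4 introduces the twisting number, and Section 5 proves Theorem 1.1.

All three theorems pass to finite direct products, so we treat only irreducible types.

## 2. Preliminaries on Garside Germs and Affine Artin Groups

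### 2.1. Garside germs

**Definition 2.1.** A *Garside germ* is a set $L$ with a partially defined product, a unit $1$, an element $\Delta$ and a function $\ell:L\to\mathbb Z_{\ge0}$ such that:

1. $(ab)d$ is defined if and only if $a(bd)$ is, and then they agree;
2. the product is left and right cancellative;
3. $\ell(ab)=\ell(a)+\ell(b)$, and $\ell(a)=0$ only for $a=1$;
4. every element is both a left and a right divisor of $\Delta$;
5. $L$ is a lattice under left divisibility.

The elements of $L$ are called *simple*. Define $\partial a$ by $a\,\partial a=\Delta$. Then $\varphi=\partial^2$ is an automorphism of $L$. Let $G=G(L)$ be the group generated by $L$ with the products of $L$ as relations, and let $G^+$ be the submonoid generated by $L$. We use the following standard facts [DDGKM, Chapters I, V and VI].

- Setting $g\le g'$ when $g^{-1}g'\in G^+$ defines a left invariant lattice order on $G$, with $[1,\Delta]=L$. Right divisibility is a lattice order too, and $\ell$ extends to a homomorphism $G\to\mathbb Z$.
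- We have $\varphi(g)=\Delta^{-1}g\Delta$, so right multiplication by $\Delta$ preserves $\le$. Every element lies between two powers of $\Delta$.
- For $g\le g'$, the *normal path* from $g$ to $g'$ has vertices $g_j=g'\wedge g\Delta^j$ and simple *letters* $a_j=g_{j-1}^{-1}g_j$. Its subpaths are normal paths. The words arising in this way are those with $\partial a_j\wedge a_{j+1}=1$ for all $j$.
- Every element has a unique *normal form* $\Delta^ra_1\cdots a_l$, where $a_1\cdots a_l$ is such a word with no letter equal to $1$ or $\Delta$.

When $L$ is finite, $G$ is a *Garside group of finite type*. Such a group is torsion free.

**Definition 2.2.** A Garside germ is *cofinite* if the pairs $(a,b)$ with $ab$ defined form finitely many $\varphi$-orbits. A simple element is *horizontal* if its $\varphi$-orbit is finite, and *vertical* otherwise.

Let $L$ be cofinite. The horizontal elements form a finite set $L_0$, and we fix $h\ge1$ such that $\varphi^h$ is trivial on it. We give each vertical element an integer *position* so that
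$$\operatorname{pos}(\varphi a)=\operatorname{pos}(a)+1 .$$
By cofiniteness there is a constant $B$ with the following property.

> **(B)** If $ab=d$ in $L$, then the positions of any two vertical elements among $a,b,d$ differ by at most $B$.

Let $F\subset G$ be the fixed subgroup of $\varphi^h$. It is a sublattice containing $\Delta$. It consists of the elements whose normal forms have only horizontal letters, so $F=G(L_0)$.

### 2.2. The completion of an affine Artin group

Let $W$ be an irreducible affine Coxeter group with Artin group $A$, and let $c$ be a Coxeter element. Let $P=[1,c]$ be the interval in the absolute order. The product $ab$ is defined in $P$ when it lies in $P$ and reflection lengths add.

Some power $c^h$ is a translation along the axis of $c$. An element of $W$ with a fixed point is called *elliptic*. It is *horizontal* if its fixed space contains a line parallel to the axis, and *vertical* otherwise.

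**Example 2.3.** In type $\widetilde A_1$ we have $P=\{1,c\}\cup\{a_j:j\in\mathbb Z\}$ with $a_ja_{j+1}=c$. This is a cofinite Garside germ, and $A=G(P)$ is free of rank two. Section 3 applies to it as it stands, and its conjugacy problem is classical. We exclude this type in the rest of this section and in Sections 4 and 5.

**Theorem 2.4** (McCammond–Sulway [MS]; see also [PS]). *There is a Garside germ $L$ with $\Delta=c$, which contains $P$ and a finite subgerm $L_0$ commuting with $c^h$, and has the following properties.*

1. *$L=P\cup L_0$, and every product in $L$ has all three terms in $P$ or all three in $L_0$. The set $P\setminus L_0$ consists of the vertical elliptic elements of $P$, and $\partial$ permutes it.*
2. *$L_0=L_{0,1}\times\dots\times L_{0,k}$, with one factor for each component $A_{n_i-1}$ of the horizontal root system. The factor $L_{0,i}$ is the germ of the dual braid monoid of type $B_{n_i}$.*
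3. *Call an element of $L_{0,i}$* large *if its noncrossing partition has a zero block, and* small *otherwise. Then $P\cap L_0$ consists of the tuples with all entries small, which are the horizontal elliptic elements of $P$, and the tuples with all entries large, which are their complements.*
4. *$A\cong G(P)$, and $G(L)$ is the amalgam $A*_DF$, where $F=G(L_0)$ and $D$ is generated by $P\cap L_0$.*

We call a tuple small if all its entries are. Write $F=F_1\times\dots\times F_k$ and $\Delta=(\Delta_1,\dots,\Delta_k)$. Let $\nu_i:F\to\mathbb Z$ be the homomorphism that is $1$ on a tuple whose $i$th entry is large and $0$ on the other tuples. The group $F_i$ is generated by $\Delta_i$ and the small elements, and $\Delta_i$ permutes the small elements by conjugation. Hence $D$ is the kernel of
$$\bar\nu=(\nu_1,\dots,\nu_k):F\to\mathbb Z^k/\mathbb Z(1,\dots,1).$$

The numbers $n_i$ are the tail lengths of the $T_{\mathbf n,\mathbf w}$ quiver of the same type [GK], with tails of length one omitted.

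| Type | $\widetilde A_{p,q}$ | $\widetilde B_n$ | $\widetilde C_n$ | $\widetilde D_n$ | $\widetilde E_6$ | $\widetilde E_7$ | $\widetilde E_8$ | $\widetilde F_4$ | $\widetilde G_2$ |
|---|---|---|---|---|---|---|---|---|---|
| $\mathbf n$ | $(p,q)$ | $(n-1,2)$ | $(n)$ | $(n-2,2,2)$ | $(3,3,2)$ | $(4,3,2)$ | $(5,3,2)$ | $(3,2)$ | $(2)$ |

**Lemma 2.5.** *The germ $L$ is cofinite, and its vertical elements in the sense of Definition 2.2 are those of $P\setminus L_0$.*

*Proof.* A vertical elliptic element commutes with no nonzero translation along the axis, so its $\varphi$-orbit is infinite. This proves the second claim. Such an element has finitely many divisors, since they all fix its fixed space pointwise.

Every vertical mirror crosses the axis, and the mirrors are locally finite. So there are finitely many orbits of vertical reflections. A vertical reflection $r\in P$ has finitely many multiples in $L$, because $\partial r$ is vertical. Every vertical element is a multiple of a vertical reflection, so there are finitely many orbits of vertical elements.

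Finally, if $ab$ is defined and one factor is vertical, then the other factor divides its left or right complement. That complement is vertical, which leaves finitely many choices. ∎

### 2.3. Tails and tubes

Choose a connected tame hereditary algebra $\Lambda$ over a finite field, with Weyl group $W$ and Coxeter transformation $c$. Let $V=K_0(\Lambda)\otimes\mathbb R$, with Euler form $\langle\ ,\ \rangle$ and null root $\delta$. The *defect* is $\varepsilon(\beta)=\langle\beta,\delta\rangle$. We use the following facts.

**(R1)** [IS, HK] Exceptional sequences $(E_1,\dots,E_r)$ correspond bijectively to reduced reflection factorizations $s_{E_1}\cdots s_{E_r}$ of elements of $P$. The subcategory generated by the sequence depends only on the product $a$. We call it $\mathcal C_a$ and write $V_a\subset V$ for its span.

If $ab$ is defined, then $V_{ab}=V_a\oplus V_b$, and $\operatorname{Hom}$ and $\operatorname{Ext}^1$ from $\mathcal C_b$ to $\mathcal C_a$ vanish. We have $V_{\varphi a}=c^{-1}V_a$, and $\delta\notin V_a$ when $a$ is elliptic.

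**(R2)** [DR] An indecomposable module is preprojective, regular or preinjective according as its defect is positive, zero or negative. For regular $S$ we have $\operatorname{Ext}^1(E,S)=0$ if $E$ is preprojective, and $\operatorname{Hom}(E,S)=0$ if $E$ is preinjective. Moreover $c^h\beta-\beta$ is a fixed nonzero multiple of $\varepsilon(\beta)\delta$.

**(R3)** [DR] The regular modules form a uniserial abelian category, which is a sum of mutually orthogonal tubes. The tubes of rank greater than one have ranks $n_1,\dots,n_k$, and $\sum(n_i-1)=\dim V-2$. The simple objects $S_{ij}$ of the $i$th tube, $j\in\mathbb Z/n_i$, satisfy $c[S_{ij}]=[S_{i,j-1}]$. Their classes sum to a positive multiple of $\delta$.

The horizontal roots are the roots of defect zero. So the $i$th tube corresponds to the factor $L_{0,i}$, and an elliptic $a\in P$ is small exactly when $\mathcal C_a$ consists of regular modules.

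## 3. Finite Quotients of Cofinite Germs

In this section $L$ is any cofinite Garside germ. Fix a multiple $N$ of $h$ with $N>4B$, and put $\psi=\varphi^N$.

### 3.1. The quotient germ

Let $\bar L=L/\langle\psi\rangle$, a finite set. Define $\bar a\,\bar b=\overline{ab}$ whenever there are representatives for which $ab$ is defined.

**Theorem 3.1.** *$\bar L$ is a Garside germ. The group $\bar G=G(\bar L)$ is obtained from $G$ by making $\Delta^N$ central.*

*Proof.* Suppose that $ab$ and $a\,\psi^j(b)$ are both defined. If $a$ and $b$ are vertical, then (B) gives $|jN|\le2B$, so $j=0$. If either is horizontal, then the two pairs lie in one $\psi$-orbit. Thus the product is well defined.

When $\bar a\bar b$ is defined, any lift of one factor is composable with some lift of the other. Associativity follows by lifting the three factors one after another.

For cancellation, suppose that $ab=d$ and $ab'=\psi^j(d)$. If $a$ and $d$ are vertical, then $j=0$ by (B), so $b'=b$. If $d$ is horizontal, then again $b'=b$. If $a$ is horizontal, then $b'=\psi^j(b)$. Right cancellation is symmetric. Axioms 3 and 4 are inherited from $L$.

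A finite poset with a maximum and with meets is a lattice, so it remains to find meets. The common lower bounds of $\bar a$ and $\bar b$ are the images of the divisors of the elements
$$m_j=a\wedge\psi^j(b),\qquad j\in\mathbb Z.$$
If $a$ or $b$ is horizontal, then all the $m_j$ have the same image, which is the meet.

Suppose that both are vertical. If $m_j$ is vertical, then $|\operatorname{pos}a-\operatorname{pos}b-jN|\le2B$, and this holds for at most one $j$. If $m_j$ is horizontal, then it is fixed by $\psi$, so $m_j\le m_i$ for every $i$. Hence one of the $m_j$ is largest, and its image is the meet.

The last claim follows by comparing presentations. ∎

**Example 3.2.** For the germ of Example 2.3, $\bar L$ is the germ of the dual braid monoid of dihedral type $I_2(2N)$.

**Corollary 3.3.** *An element $g\neq1$ of $G$ has nontrivial image in $\bar G$ for all large $N$.*

*Proof.* For fixed $a$ and $b$ and large $N$, the proof above shows that $\bar a\wedge\bar b=\overline{a\wedge b}$. So for large $N$ the normal form of $g$ maps to a normal form. ∎

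### 3.2. The kernel

**Theorem 3.4.** *The kernel $K$ of $G\to\bar G$ is free.*

*Proof.* Let $Z$ be the complex with vertex set $\bar G$ and one simplex $(g;a_1,\dots,a_d)$ for each $g\in\bar G$ and each tuple in $L\setminus\{1\}$ whose product is defined. The vertices of this simplex are $g,\ g\bar a_1,\ \dots,\ g\bar a_1\cdots\bar a_d$. The complex $Z/\bar G$ has fundamental group $G$, so $\pi_1(Z)=K$.

Let $Z_n$ be the full subcomplex on $\bar G^+\Delta^{-n}$. These subcomplexes exhaust $Z$. Right multiplication by $\Delta$ on vertices, together with $\varphi$ on labels, gives an isomorphism $R:Z_{n+1}\to Z_n$.

For an edge $(g;a)$ with $a\ne\Delta$, the triangles $(g;a,\partial a)$ and $(g\bar a;\partial a,\varphi a)$ show that the edge paths $a\cdot\Delta$ and $\Delta\cdot\varphi(a)$ from $g$ are homotopic. These triangles lie in $Z_n$ whenever $g$ does. Hence $R$ and the inclusion $Z_n\subset Z_{n+1}$ are inverse equivalences of fundamental groupoids. It follows that $K=\pi_1(Z_0)$.

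Now build $Z_0$ from the vertex $1$ by adding vertices in order of length. Adding $g$ attaches a cone on the order complex of
$$Q(g)=\{u\in L\setminus\{1\}:\bar u\text{ is a right divisor of }g\},$$
ordered by right divisibility. Let $\bar t$ be the largest simple right divisor of $g$. Then $Q(g)$ is the union of the lower ideals $Q_j$ of nontrivial right divisors of $\psi^j(t)$. Each $Q_j$ has a maximum, so it is contractible.

If $t$ is horizontal, then the $Q_j$ all coincide. If $t$ is vertical, then (B) shows that two different $Q_j$ share only horizontal elements. They therefore meet in the set of all nontrivial horizontal right divisors of $t$. This set is closed under joins, so it is either empty or has a maximum.

In every case $Q(g)$ is contractible or is a disjoint union of contractible complexes. Up to homotopy, attaching a cone on it only attaches edges. Thus $Z_0$ is homotopy equivalent to a graph. ∎

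*Proof of Theorem 1.3.* By Theorem 2.4 and Lemma 2.5, $A$ is a subgroup of $G(L)$ for a cofinite germ $L$. Restrict the maps $G\to\bar G$ to $A$, and apply Theorem 3.1, Corollary 3.3 and Theorem 3.4. ∎

### 3.3. The Farrell–Jones conjecture

Let $\mathcal{FJ}$ be the class of groups satisfying the conjecture in the form stated in Theorem 1.2. We use three known results.

1. Garside groups of finite type are Helly groups [HO2], and Helly groups lie in $\mathcal{FJ}$ [CCGHO, KR].
2. Normally poly-free groups lie in $\mathcal{FJ}$ [BKW]. This includes extensions of a countable free group by $\mathbb Z$.
3. The class $\mathcal{FJ}$ is closed under subgroups and finite products. If $\pi:G\to Q$ is a homomorphism such that $Q$ and the preimages of all cyclic subgroups of $Q$ lie in $\mathcal{FJ}$, then so does $G$ (see [GMR]).

*Proof of Theorem 1.2.* The group $\bar G$ is torsion free and lies in $\mathcal{FJ}$. By Theorem 3.4, the preimage in $G$ of a cyclic subgroup of $\bar G$ is free or free-by-$\mathbb Z$. Hence $G$ lies in $\mathcal{FJ}$, and so does its subgroup $A$. ∎

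## 4. The Twisting Number

From now on $L$ is the germ of Theorem 2.4. We write $X\approx Y$ when $|X-Y|$ is bounded by a constant depending only on $L$ and the choices made once and for all. In particular, the constant never depends on the length of a word or a path.

### 4.1. Rotation numbers of the tails

Fix a tail $i$. We recall the usual picture of $F_i$ as the braid group of $n_i$ points in an annulus [Bs, MS]. Lift it to the strip $\mathbb R\times[-1,1]$, with punctures at the half-integers of the central line. *Gap* $j$ lies between the punctures $j-\frac12$ and $j+\frac12$, and corresponds to $S_{ij}$.

A small element is a periodic noncrossing partition of the punctures into finite blocks, which we draw as polygons above the central line. It rotates each polygon by one step, so that the rightmost vertex travels along the top edge to the leftmost position. The element $\Delta_i$ moves every puncture one step to the right. In a word, the left letter acts first.

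The reflection in the exceptional module with regular composition factors $S_{i,a+1},\dots,S_{ib}$ is the half twist joining $a+\frac12$ to $b+\frac12$. These conventions agree with (R1). Indeed, $\varphi$ shifts gaps to the right, and for $n_i\geq3$ the exceptional pair $(S_{ij},S_{i,j-1})$ gives the rotation of a triangle.

For small $u$, call $j$ *covered* if gap $j$ lies under an edge of a polygon of $u$. Equivalently, $S_{ij}$ is a regular composition factor of a module in $\mathcal C_u$. The blocks are finite, so not every $j$ is covered. Define
$$\theta_{u,i}(j)=\max\{j'\le j: j'\text{ is not covered}\}.$$
This map is nondecreasing and commutes with translation by $n_i$.

**Lemma 4.1.** *There is a function $\rho_i:F_i\to\mathbb Z$ such that $\rho_i(ff')\approx\rho_i(f)+\rho_i(f')$ and $\rho_i(\Delta_i^j)=j$, and such that for small $u_1,\dots,u_l$*
$$\rho_i(u_1\cdots u_l)=\theta_{u_l,i}\circ\dots\circ\theta_{u_1,i}(0).$$

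*Proof.* Consider homotopy classes of arcs in the punctured strip that run from the top boundary to a puncture or to the bottom boundary, with endpoints free to slide along the boundary. Lift them to the universal cover so that they start on a fixed lift of the top boundary. Their other ends then order them from left to right, as in [SW]. The group $F_i$ preserves this order and commutes with translation by $n_i$.

Let $X_j$ be the straight arc through gap $j$, and let $Y_j$ be the straight arc to the puncture $j+\frac12$. Then $X_j<Y_j<X_{j+1}$, and every arc lies between two of the $X_j$. Set
$$\rho_i(f)=\max\{j:X_j\le X_0\cdot f\}.$$
By monotonicity and periodicity, $X_j\cdot f$ lies within a bounded number of gaps of $X_{j+\rho_i(f)}$ for every $j$. This gives the first property, and the second is clear.

Let $u$ be small. Put $a=\theta_{u,i}(j)$, and let $b\ge j$ be maximal such that $a+1,\dots,b$ are covered. The arc $X_a$ misses the polygons, so $u$ fixes it. The punctures $a+\frac12$ and $b+\frac12$ are the extreme vertices of an outermost block, possibly a singleton, so $Y_b\cdot u=Y_a$. Therefore
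$$X_j\cdot u\ge X_{\theta_{u,i}(j)},\qquad Y_j\cdot u\le Y_{\theta_{u,i}(j)}.$$
Write $\theta$ for the composite in the statement. Induction gives
$$X_{\theta(0)}\le X_0\cdot u_1\cdots u_l<Y_0\cdot u_1\cdots u_l\le Y_{\theta(0)}<X_{\theta(0)+1}.\qquad∎$$

### 4.2. Transport of vertical elements

For $\beta\in V$, define the *masses*
$$m_{ij}(\beta)=\frac{\langle\beta,S_{ij}\rangle}{\langle S_{ij},S_{ij}\rangle}.$$
By (R3), $\sum_jm_{ij}=\lambda_i\varepsilon$ for some $\lambda_i>0$, and the common kernel of all the masses is $\mathbb R\delta$. The class of $S_{il}$ has mass $1$ at $(i,l)$, mass $-1$ at $(i,l-1)$, and no other mass. Put
$$\Pi=\{\beta\in V:\varepsilon(\beta)=1\text{ and all }m_{ij}(\beta)\ge0\}.$$
This set is invariant under $c$, and is compact modulo $\mathbb R\delta$.

If $a$ is vertical, then $\mathcal C_a$ contains a nonregular exceptional module $E$, and $[E]/\varepsilon(E)\in\Pi$ by (R2). Since $\delta\notin V_a$, the set $\Pi\cap V_a$ is nonempty and compact.

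Choose a linear form $\mu_0$ with $\mu_0(\delta)\ne0$. By (R2), a suitable multiple $\mu$ of $\sum_{t=0}^{h-1}\mu_0\circ c^t$ satisfies
$$\mu(c^{-1}\beta)=\mu(\beta)+\varepsilon(\beta).$$
In particular $\mu(S_{ij})=\mu_i$ does not depend on $j$. There are finitely many orbits of vertical elements, so
$$\mu(\beta)\approx\operatorname{pos}(a)\qquad\text{for }\beta\in\Pi\cap V_a.\tag{1}$$

For small $u$, define a linear map $\pi_u:V\to V$ by subtracting from $\beta$ the unique combination of covered $S_{ij}$ that makes all covered masses zero. Subtracting $[S_{il}]$ moves one unit of mass from $l$ to $l-1$. So $\pi_u$ moves the mass at $(i,j)$ to $(i,\theta_{u,i}(j))$. It preserves $\Pi$, and
$$\mu(\pi_u\beta)-\mu(\beta)=\sum_i\mu_i\sum_{j=1}^{n_i}m_{ij}(\beta)\big(\theta_{u,i}(j)-j\big).\tag{2}$$

**Lemma 4.2.** *If $u$ is small, $a$ is vertical and $ua$ is defined, then $\pi_u(V_{ua})\subset V_a$.*

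*Proof.* The map $\pi_u$ kills $V_u$. So it suffices to show that $\pi_u$ fixes or kills the class of each exceptional module $E\in\mathcal C_a$. By (R1), $\operatorname{Hom}(E,M)=0=\operatorname{Ext}^1(E,M)$ for all $M\in\mathcal C_u$.

Suppose that $E$ is not regular, or that $E$ is regular and its regular top is not covered. Then the numbers $\langle E,S\rangle$, for $S$ covered, are all $\geq0$ or all $\leq0$. They sum to zero over the composition factors of any $M\in\mathcal C_u$. Hence they all vanish, and $\pi_u$ fixes $[E]$.

Now suppose that $E$ is regular with covered top $S$. Some indecomposable $M\in\mathcal C_u$ has a regular submodule $M'$ with top $S$. By uniseriality, one of $E$ and $M'$ is a quotient of the other. Since $\operatorname{Hom}(E,M)=0$, it is $E$ that is a quotient of $M'$. So all composition factors of $E$ are covered, and $\pi_u$ kills $[E]$. ∎

Put $\kappa_i=\mu_i\lambda_i$, and define $\rho:F\to\mathbb R$ by
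$$\rho=-\sum_i\kappa_i\rho_i+\Big(\sum_i\kappa_i-1\Big)\nu_1 .$$
Then $\rho(ff')\approx\rho(f)+\rho(f')$ and $\rho(\Delta^j)=-j$.

**Theorem 4.3.** *Let $u_1,\dots,u_l$ be horizontal and $a_0,\dots,a_l$ be vertical simple elements. Suppose that each $u_ja_j$ is defined in $L$ and that $a_{j-1}\le u_ja_j$. Then*
$$\rho(u_1\cdots u_l)+\operatorname{pos}(a_l)\approx\operatorname{pos}(a_0).$$

*Proof.* Each $u_j$ divides the left complement of $a_j$, which is vertical elliptic. So $u_j$ is small.

Choose $\beta_0\in\Pi\cap V_{a_0}$ and set $\beta_j=\pi_{u_j}\beta_{j-1}$. By Lemma 4.2, $\beta_j\in\Pi\cap V_{a_j}$ for all $j$. Let $\theta_i=\theta_{u_l,i}\circ\dots\circ\theta_{u_1,i}$. Summing (2) and following each mass gives
$$\mu(\beta_l)-\mu(\beta_0)=\sum_i\mu_i\sum_{j=1}^{n_i}m_{ij}(\beta_0)\big(\theta_i(j)-j\big).$$

The map $\theta_i$ is nondecreasing and commutes with translation by $n_i$. So $\theta_i(j)-j$ differs from $\theta_i(0)$ by at most $n_i$. The masses on the $i$th tail are nonnegative and sum to $\lambda_i$. By Lemma 4.1, and since $\nu_1$ vanishes on small elements,
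$$\mu(\beta_l)-\mu(\beta_0)\approx\sum_i\kappa_i\theta_i(0)=-\rho(u_1\cdots u_l).$$
Now apply (1). ∎

### 4.3. Twisting along normal paths

For $g\in G$, the set $\{f\in F:f\le g\}$ is nonempty and closed under joins, and $\ell$ is bounded above on it. Let $p(g)$ be its maximum, and put
$$e(g)=g\wedge p(g)\Delta .$$
The maps $p$ and $e$ preserve meets. They commute with left multiplication by $F$ and with right multiplication by $\Delta$. If $g\notin F$, then $e(g)\ne p(g)$, so the simple element $p(g)^{-1}e(g)$ is vertical by maximality of $p(g)$.

The *twisting number* of $g$ is
$$\operatorname{tw}(g)=\begin{cases}\rho(g)&g\in F,\\ \rho(p(g))+\operatorname{pos}\big(p(g)^{-1}e(g)\big)&g\notin F.\end{cases}$$
The properties of $\rho$ give
$$\operatorname{tw}(fg)\approx\rho(f)+\operatorname{tw}(g)\quad(f\in F),\qquad \operatorname{tw}(g\Delta^j)\approx\operatorname{tw}(g)\quad(g\notin F,\ j\in\mathbb Z).\tag{3}$$

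**Lemma 4.4.** *Let $a$ be simple and let $g\in G$.*

1. *If $g$ and $ga$ are both in $F$, or both outside $F$, then $\operatorname{tw}(g)\approx\operatorname{tw}(ga)$.*
2. *If one of them is $f\in F$ and the other is $t\notin F$, then $\operatorname{tw}(t)\approx\rho(f)+\operatorname{pos}(a)$.*

*Proof.* Call $(f,t)$ an *exit* if $f\in F$, $t\notin F$ and $f\le t\le f\Delta$. Give it the value $\rho(f)+\operatorname{pos}(f^{-1}t)$. We claim that two exits with $f\le f'\le f\Delta$ and $t\le t'\le t\Delta$ have approximately equal values.

Since $L_0$ is finite, $\rho(f)\approx\rho(f')$. Put $m=t\wedge f'$. Then $t'\le m\Delta$, so each of the triples
$$(f,m,t),\quad(f,m,f'),\quad(m,t,t'),\quad(m,f',t')$$
describes a product in $L$. If $m\in F$, consider the elements $f^{-1}t,\ m^{-1}t,\ m^{-1}t',\ f'^{-1}t'$. If $m\notin F$, consider $f^{-1}t,\ f^{-1}m,\ m^{-1}f',\ f'^{-1}t'$. In both cases all four elements are vertical, and consecutive ones occur in a common product. The claim follows from (B).

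Part 1 is clear inside $F$. Outside $F$, apply the claim to $(p(g),e(g))$ and $(p(ga),e(ga))$.

For part 2 with $t=fa$, apply the claim to $(f,t)$ and $(p(t),t)$. If instead $f=ta$, then $t\Delta=f\,\partial a$, and we conclude by (3) and (B). ∎

**Theorem 4.5.** *If the normal path from $g$ to $g'$ does not meet $F$, then $\operatorname{tw}(g)\approx\operatorname{tw}(g')$.*

*Proof.* Call a sequence of exits $(f_j,t_j)$ a *ladder* if
$$f_{j-1}\le f_j,\qquad t_{j-1}\le t_j,\qquad t_j\le f_{j-1}\Delta .$$
Apply Theorem 4.3 to $u_j=f_{j-1}^{-1}f_j$ and $a_j=f_j^{-1}t_j$. With Lemma 4.4, it shows that the first and last $t_j$ of a ladder have approximately equal twisting numbers. We will cover the path by two ladders.

Let $g_0,\dots,g_l$ be the path, and put $p_j=p(g_j)$ and $e_j=e(g_j)$. Then $(p_j,e_j)$ is an exit and $\operatorname{tw}(e_j)=\operatorname{tw}(g_j)$. Since $p$ and $e$ preserve meets,
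$$p_j=p_l\wedge p_0\Delta^j,\qquad e_j=e_l\wedge e_0\Delta^j .$$
Set $q_j=e_l\wedge p_0\Delta^j$, so that $p_j\le q_j\le e_j$ and $q_0=p_0$. Let $r$ be the largest index with $q_r\in F$.

For $j\le r$ we have $q_j=q_r\wedge p_0\Delta^j\in F$, and therefore $q_j=p_j$. For $j<r$ it follows that
$$e_j\le e_l\wedge p_0\Delta^{j+1}=p_{j+1}.$$
Hence $(p_{r-i}\Delta^i,\ e_{r-i}\Delta^i)$, for $0\le i\le r$, is a ladder. By (3), $\operatorname{tw}(e_0)\approx\operatorname{tw}(e_r)$. This finishes the proof if $r=l$.

For $j>r$ the pair $(p_j,q_j)$ is an exit, and
$$q_j\le p_l\Delta\wedge p_0\Delta^j=p_{j-1}\Delta .$$
These exits form a second ladder, so $\operatorname{tw}(q_{r+1})\approx\operatorname{tw}(q_l)$. Finally, Lemma 4.4 gives $\operatorname{tw}(q_j)\approx\operatorname{tw}(e_j)$ for $j>r$, and $\operatorname{tw}(e_r)\approx\operatorname{tw}(e_{r+1})$. ∎

## 5. The Conjugacy Problem

### 5.1. Twisting of conjugators

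A *sheet* is a coset $\alpha=gF$. A simple letter joins two vertices of the same sheet exactly when it is horizontal. Sheets are sublattices stable under right multiplication by $\Delta^{\pm1}$. So a normal path that leaves a sheet never returns to it.

Choose a base point $o_\alpha$ in each sheet, with $o_F=1$, and put
$$d_\alpha(v,v')=\big|\operatorname{tw}(o_\alpha^{-1}v)-\operatorname{tw}(o_\alpha^{-1}v')\big| .$$
Each $d_\alpha$ satisfies the triangle inequality. Let $|g|$ be word length with respect to the finite generating set consisting of $L_0$ and the vertical elements of position $0$. By (3), Lemma 4.4 and Theorem 4.5, there is a constant $C\ge1$ with the following properties.

- **(a)** $|d_{g\alpha}(gv,gv')-d_\alpha(v,v')|\le C$.
- **(b)** $d_\alpha(v,vg)\le C|g|$.
- **(c)** If the normal path from $v$ to $v'$ misses $\alpha$, then $d_\alpha(v\Delta^i,v'\Delta^j)\le C$ for all $i,j$.

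In particular, $d_\alpha(v,v')\le C$ whenever $v$ and $v'$ lie in a common sheet other than $\alpha$.

**Lemma 5.1.** *Let $\alpha\ne\beta$ be sheets, and let $a\in\alpha$, $b\in\beta$ and $v\in G$. Then $d_\alpha(b,v)\le2C$ or $d_\beta(a,v)\le2C$.*

*Proof.* Take the normal path from $b$ to some $v\Delta^r\ge b$. If it misses $\alpha$, apply (c). Otherwise let $a'$ be one of its vertices in $\alpha$. The rest of the path misses $\beta$, so $d_\beta(a',v)\le C$. Also $d_\beta(a,a')\le C$. ∎

In the next two results, suppose that $xU=Uy$, where $|x|,|y|\le s$ and $s\ge1$. Let $\sigma$ be the normal path from $1$ to some $U\Delta^r\ge1$.

**Theorem 5.2.** *If $x\alpha\ne\alpha$, then $d_\alpha(1,U)\le30Cs$.*

*Proof.* Put $E=3Cs$ and choose $b\in\alpha$. Write $\alpha_j=x^j\alpha$, $b_j=x^jb$ and $d_j=d_{\alpha_j}$. By (a) and (b):

> $(*)$ Each of $d_j(1,U)$, $d_j(1,b_l)$ and $d_j(b_l,U)$ changes by at most $E$ when all its indices are raised by one.

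Suppose that $d_0(1,U)>10E$. Then $d_0(1,U)$ and $d_1(1,U)$ both exceed $9E$. By Lemma 5.1, one of $d_1(1,b_0)$ and $d_0(1,b_1)$ is at most $E$. Replacing $(x,y,\alpha,b)$ by $(x^{-1},y^{-1},\alpha_1,b_1)$ if necessary, we may assume that $d_1(1,b_0)\le E$.

We prove the following for all $j\ge0$:
$$d_j(1,b_{j-1})\le E\qquad\text{and}\qquad d_j(b_{j+1},U)\le E.\tag{$H_j$}$$

We have $d_1(b_0,U)>8E$, so Lemma 5.1 gives $d_0(b_1,U)\le E$. Hence $d_0(1,b_1)>8E$, and $(*)$ gives $d_{-1}(1,b_0)>7E$. By Lemma 5.1, $d_0(1,b_{-1})\le E$. This is $(H_0)$.

It follows that $d_0(b_{-1},b_1)>7E$. Applying (a) with $g=x^j$ gives $d_j(b_{j-1},b_{j+1})>6E$ for every $j$. Therefore $(H_j)$ implies
$$d_j(1,b_{j+1})>5E,\qquad d_j(b_{j-1},U)>5E,\qquad d_j(1,U)>4E.\tag{4}$$
The first inequality and Lemma 5.1 give $d_{j+1}(1,b_j)\le E$. The second and $(*)$ give $d_{j+2}(b_{j+1},U)>3E$, and then Lemma 5.1 gives $d_{j+1}(b_{j+2},U)\le E$. This is $(H_{j+1})$.

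So (4) holds for all $j\ge0$. By its last inequality and (c), the path $\sigma$ meets every $\alpha_j$ with $j\geq0$. It reaches $\alpha_j$ strictly before $\alpha_{j+1}$, since otherwise (c) would give $d_j(1,b_{j+1})\le2C$. This is impossible, because $\sigma$ is finite. ∎

For a constant $C'$, let $\Omega_s$ be the set of $g\in G$ such that $g\Delta^s$ is a product of $2s$ simple elements, with the positions of the vertical factors lying in an interval of length $C's^2$. This set is a union of finitely many $\varphi$-orbits.

**Corollary 5.3.** *There is a choice of $C'$, depending only on $G$, such that $v^{-1}xv\in\Omega_s$ for every vertex $v$ of $\sigma$.*

*Proof.* The set of $v$ with $v\Delta^{-s}\le xv\le v\Delta^s$ contains $1$ and $U$. It is closed under meets and under right multiplication by $\Delta^{\pm1}$, so it contains $\sigma$. Thus for $v\in\sigma$, the normal path $\eta$ from $v$ to $xv\Delta^s$ may be taken to have $2s$ letters.

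We first show that $d_\alpha(v,xv)=O(s)$ for every sheet $\alpha$ containing neither $v$ nor $xv$. If $x\alpha=\alpha$, then (3) gives $d_\alpha(v,xv)\approx d_\alpha(1,x)\le Cs$.

Suppose that $x\alpha\ne\alpha$. One of the two parts into which $v$ cuts $\sigma$ misses $\alpha$. By (c) and Theorem 5.2, $d_\alpha(1,v)\le31Cs$. The same bound holds for the sheet $x^{-1}\alpha$, so $d_\alpha(x,xv)\le32Cs$ by (a). Together with (b), this gives $d_\alpha(v,xv)\le64Cs$.

Now let $a$ and $a'$ be vertical letters of $\eta$ with only horizontal letters between them. The vertices between them lie in one sheet $\alpha$, which $\eta$ meets nowhere else. Let $t$ and $t'$ be the vertices just before and just after this stretch. By (c), $d_\alpha(t,t')\le d_\alpha(v,xv)+2C$.

The function $\rho$ changes by $O(s)$ along the stretch. Lemma 4.4 therefore gives
$$|\operatorname{pos}a-\operatorname{pos}a'|=O(s).$$
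Since $\eta$ has $2s$ letters, all its positions lie in an interval of length $O(s^2)$. ∎

### 5.2. The algorithm

The germ $L$ is described by finitely many orbits of products. Meets in $L$ can be found by a finite search, because $L_0$ is finite and vertical elements have finitely many divisors. So normal forms in $G$ are computable.

We can also decide whether two elements lie in the same $\varphi$-orbit. If the normal form of one of them has a vertical letter, its position determines the only possible power of $\varphi$. Otherwise there are $h$ powers to test.

**Lemma 5.4.** *Given $y',y''\in G$, one can decide whether there are a vertical simple element $u$ and an integer $j$ with $u^{-1}y'u=\varphi^j(y'')$.*

*Proof.* Suppose that $u$ and $j$ exist. If $y'\in F$, we may apply a power of $\varphi^h$ to the equation and assume that $0\le\operatorname{pos}u<h$.

If $y'\notin F$, then $y'F\ne F$. The element $U=u\Delta^{-j}$ conjugates $y'$ to $y''$, and $d_F(1,U)\approx|\operatorname{pos}u|$ by (3) and Lemma 4.4. So Theorem 5.2 bounds $|\operatorname{pos}u|$ in terms of $|y'|$ and $|y''|$.

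In both cases there is a computable finite list of elements $u$ to test. ∎

*Proof of Theorem 1.1.* Let $x,y\in A$ have word length at most $s$ in $G$, with $s\geq1$. If they are conjugate, then both lie in $\Omega_s$ by Corollary 5.3. So we may assume that they do.

List one representative of each $\varphi$-orbit in $\Omega_s$. These are the vertices of a finite graph with two kinds of edges.

- Join $y'$ to $y''$ by a *vertical edge* if $u^{-1}y'u$ lies in the orbit of $y''$ for some vertical simple $u$.
- For each horizontal simple $u$ with the same property, add a *horizontal edge* from $y'$ to $y''$ with label $\bar\nu(u)$.

This graph is computable by Lemma 5.4. Edges may be traversed backwards, with the label negated. Call a walk *admissible* if it is a concatenation of vertical edges and of horizontal walks with total label zero.

We claim that $x$ and $y$ are conjugate in $A$ if and only if their orbits are joined by an admissible walk.

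Suppose that such a walk exists. The element $\Delta$ and all vertical simple elements lie in $A$. Since $\bar\nu(\Delta)=0$, a horizontal walk of total label zero gives a conjugator in $\ker\bar\nu=D\subset A$. So $x$ and $y$ are conjugate in $A$.

Conversely, let $xU=Uy$ with $U\in A$. By Corollary 5.3, the letters of $\sigma$ define a walk from the orbit of $x$ to the orbit of $y$. Here we use that $\varphi$ preserves both $\bar\nu$ and verticality. It remains to show that every maximal run of horizontal letters has product in $D$.

If not, let $f_1,\dots,f_l\in F\setminus D$ be the products of the runs that fail, and write
$$U\Delta^r=A_0f_1A_1\cdots f_lA_l,\qquad A_i\in A .$$
For $0<i<l$, the element $A_i$ is given by a normal word containing a vertical letter, so $A_i\notin F$. The normal form theorem for the amalgam $A*_DF$ then shows that $U\Delta^r\notin A$. This contradiction proves the claim.

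Finally, the labels of the horizontal walks between two given vertices form either the empty set or a coset. The subgroup of this coset is generated by the labels of a basis of cycles in their horizontal component. So we can decide whether zero is among these labels. Taking the transitive closure of this relation together with the vertical edges decides whether an admissible walk exists. ∎

**Remark 5.5.** Ignoring the labels, the same graph solves the conjugacy problem in the completion $G$. The constants $C$ and $C'$ are fixed for each type and are part of the algorithm. We have not tried to estimate them or to make the search efficient.
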